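\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\newtheorem{mcor}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{re}{Remark}[section]
\newtheorem{bsp}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\hat h}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Singularities, the cosmological constant and parallel spinors]{A topological singularity theorem for positive cosmological constant, and parallel spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider globally hyperbolic solutions of the Einstein equations with positive cosmological constant and matter obeying the strong and dominant energy conditions. We prove that if the Cauchy hypersurface is closed and admits no metric of positive scalar curvature, then some event has finite future or past lifetime. The only exceptions are exponential warped products over Ricci-flat manifolds, which are timelike incomplete as well. No expansion, genericity or asymptotic condition is assumed. Together with the recent solution of Bartnik's conjecture, this shows that vacuum initial data with arbitrary cosmological constant on a closed spin manifold with nonzero $\alpha$-invariant have a timelike complete development if and only if they carry an imaginary generalized Killing spinor.
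\end{abstract}

\maketitle

\section{Background and main results}

Throughout, $(M,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension $n+1\geq 3$, and $\Sigma\subset M$ is a compact, smooth, spacelike Cauchy hypersurface. We write $h$ for its induced metric, $\nu$ for its future unit normal and $k=g(\nabla\nu,\cdot)$ for its second fundamental form. If $M$ is spin, a parallel spinor on $M$ restricts to an \emph{imaginary generalized Killing spinor} on $\Sigma$, that is, to a solution of
\begin{equation}\label{gks}
\nabla^\Sigma_e\varphi=\tfrac i2\,W(e)\cdot\varphi\qquad\forall e\in T\Sigma,
\end{equation}
where $W=-\nabla\nu$, see \cite{BGM}. Lischewski \cite{Li} solved the converse Cauchy problem for null spinors, and the resulting spacetimes were studied further in \cite{LL,AKM,AGK}.

In Riemannian geometry, topology can force a parallel spinor to exist. A closed spin manifold with $\alpha$-invariant $\alpha(\Sigma)\neq0$, for example one with nonzero $\hat A$-genus, has no metric of positive scalar curvature, and each of its metrics of nonnegative scalar curvature has a parallel spinor \cite{Hi}. We ask for a Lorentzian counterpart: what does geodesic completeness of a solution of the Einstein equations
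\begin{equation}\label{einstein}
G+\Lambda g=T,\qquad G=\Ric-\tfrac12\scal\, g,
\end{equation}
require of $\Sigma$, and when does it force a parallel spinor? We call the matter \emph{ordinary} if $T$ satisfies the dominant energy condition and the strong energy condition. The latter means that $T-\frac{\tr T}{n-1}g$ is nonnegative on timelike vectors. Vacuum is included.

For $\Lambda<0$ there are no timelike complete solutions with ordinary matter. The case $\Lambda=0$ is Bartnik's splitting conjecture \cite{Ba}, recently proved by Minguzzi, Ohanyan and Takahashi \cite{MOT}; other proofs are in \cite{Ak,GWL}. It states that if $\Ric\geq0$ on timelike vectors and $M$ is timelike geodesically complete, then $(M,g)=(\R\times S,-dt^2+\gamma)$ with $S$ closed and $\Ric^\gamma\geq0$. For $\Lambda>0$, the sign relevant to cosmology, no such splitting holds, as de Sitter space shows. This is the case we treat.

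Rescale so that $\Lambda=\frac{n(n-1)}2$, and put $\mu=G(\nu,\nu)$ and $j=G(\nu,\cdot)|_{T\Sigma}$. For ordinary matter, \eqref{einstein} implies
\begin{align}
\Ric(v,v)&\geq-n&&\text{for all unit timelike }v\in TM,\tag{R}\label{R}\\
\mu-|j|_h&\geq\tfrac{n(n-1)}2&&\text{on }\Sigma.\tag{D}\label{D}
\end{align}
Let $d$ be the Lorentzian distance. The \emph{future lifetime} of $p\in M$ is $\sup_q d(p,q)$, the supremum of the lengths of all future timelike curves issuing from $p$.

\begin{mthm}\label{main}
Assume \eqref{R} and \eqref{D}, and suppose that the manifold $\Sigma$ admits no metric of positive scalar curvature. Then, after possibly reversing the time orientation, one of the following holds.
\begin{enumerate}
\item Some point of $M$ has finite future lifetime.
\item There are a Ricci-flat metric $\gamma$ and a smooth function $\xi$ on $\Sigma$ such that $J^+(\Sigma)$ is isometric to
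\begin{equation}\label{warp}
N=\{(t,y)\in\R\times\Sigma:\ t\geq\xi(y)\},\qquad g=-dt^2+e^{-2t}\gamma .
\end{equation}
\end{enumerate}
In both cases $(M,g)$ is future timelike geodesically incomplete, and some point $p$ has $\vol I^+(p)<\infty$.
\end{mthm}

Thus on such a manifold \emph{every} choice of initial data leads to a singularity, both in the geodesic sense and in the volume sense of \cite{GH}. For $n=3$ the hypothesis covers all closed orientable manifolds other than connected sums of spherical space forms and copies of $S^2\times S^1$. The theorem needs neither a spin structure nor a bound on the dimension. It leads to the following answer to the question about parallel spinors.

\begin{mthm}\label{spin}
Let $\Sigma$ be a closed connected spin manifold with $\alpha(\Sigma)\neq0$, and let $\Lambda\in\R$.
\begin{enumerate}
\item If $\Sigma$ is a Cauchy hypersurface of a timelike geodesically complete solution of \eqref{einstein} with ordinary matter, then $\Lambda=0$, $T=0$, and the solution has a nontrivial parallel spinor.
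\item The maximal globally hyperbolic development of vacuum initial data $(\Sigma,h,k)$ with cosmological constant $\Lambda$ is timelike geodesically complete if and only if \eqref{gks} has a nontrivial solution.
\end{enumerate}
\end{mthm}

We compare Theorem \ref{main} with earlier work. Under \eqref{R}, incompleteness was known if $|\tr k|\geq n$ at every point of $\Sigma$, by work of Borde \cite{Bo}, Andersson and Galloway \cite{AG}, and Galloway and Garc\'ia-Heveling \cite{GGH}. The warped product \eqref{warp} already appears there as the borderline case. That hypothesis follows from \eqref{D} if $\scal^h\leq0$ everywhere, but the topology of $\Sigma$ only guarantees $\scal^h\le 0$ somewhere. Other results assume de Sitter-like asymptotics \cite{AG,GV}. For $n=3$, Galloway and Ling \cite{GL} obtain null incompleteness from the null energy condition and the topology, provided that $k$ is positive definite; this is weakened to a $2$-convexity condition in \cite{LRSS}. Index theory obstructs spacetimes having both a big bang and a big crunch \cite{AGl,Gl}, but those results do not concern completeness. Theorem \ref{main} makes no assumption on the sign of $k$ or on the asymptotics. To our knowledge it is new even for vacuum solutions with $\Sigma=T^3$.

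The proof studies congruences of timelike geodesics which cross $\Sigma$ obliquely. Each function $\zeta$ on $\Sigma$ defines one, and its initial expansion $\Theta[\zeta]$ is a multiple of Jang's operator. The idea of using a regularization of this operator on a fixed Cauchy hypersurface is taken from Akdemir's proof of Bartnik's conjecture \cite{Ak}. We add two observations. First, a variant of the identity of Schoen and Yau \cite{SY} shows that $|\Theta[\zeta]|<n$ implies positive scalar curvature. Secondly, if no such $\zeta$ exists, then there is a contracting congruence over an open subset of $\Sigma$ whose weighted flux is \emph{finite}. Volume then decays at the fastest rate compatible with infinite lifetime, and this forces rigidity. Horizons, which are the main difficulty in \cite{MOT,GWL}, do not have to be analysed.

Section 2 collects the facts we need about geodesic congruences and proves the scalar curvature identity. Section 3 contains the proof of Theorem \ref{main}. In Section 4 we prove Theorem \ref{spin}, show that a complete solution with $\Lambda>0$ even contains a Cauchy hypersurface whose \emph{induced} metric has positive scalar curvature, and give examples.

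\section{Relevant facts about oblique geodesic congruences}

We use standard causality theory \cite{BEE} freely. In particular, $\Sigma$ is acausal, $J^+(\Sigma)\cap J^-(q)$ is compact, and $d$ is finite, continuous and realized by causal geodesics.

Let $S\subset M$ be any smooth embedded spacelike hypersurface, with data again denoted by $h,\nu,k$. For $\zeta\in C^\infty(S)$ put
\[
w=\sqrt{1+|d\zeta|_h^2},\qquad X=w\nu-\grad_h\zeta,\qquad \hh=h+d\zeta^2 .
\]
Then $X$ is a future unit timelike field along $S$, and $g(X,e)=-d\zeta(e)$ for $e\in TS$. Further let
\begin{equation}\label{theta}
\chi=g(\nabla X,\cdot)|_{TS\times TS}=wk-\Hess_h\zeta,\qquad \Theta[\zeta]=\tr_{\hh}\chi .
\end{equation}
The operator $\Theta$ is quasilinear elliptic, does not change when a constant is added to $\zeta$, and satisfies $\Theta[0]=\tr_hk$. It changes sign if we reverse the time orientation and replace $\zeta$ by $-\zeta$.

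Let $\sigma_y(s)=\Phi(s,y)=\exp_y(sX(y))$, wherever this is defined, and put $t=s+\zeta(y)$. For $e\in TS$ the function $g(\sigma_y',\Phi_*e)$ is independent of $s$. Hence
\begin{equation}\label{gauss}
\Phi^*g=-dt^2+\hh_s,\qquad \hh_0=\hh,\qquad \chi_s:=\tfrac12\partial_s\hh_s,\qquad\chi_0=\chi,
\end{equation}
for a family $\hh_s$ of symmetric tensors on $S$. Let $\mathcal J(s,y)$ be the Jacobian of $\Phi$ with respect to $ds\,d\!\vol_{\hh}$, so that $\mathcal J(0,y)=1$. Up to the first zero of $\mathcal J(\cdot,y)$, the function $\theta=\partial_s\log\mathcal J$ is the mean curvature of the level sets of $t$. It satisfies $\theta(0,\cdot)=\Theta[\zeta]$, and under \eqref{R} the Raychaudhuri equation gives
\begin{equation}\label{ray}
\partial_s\theta=-|\chi_s|^2-\Ric(\sigma_y',\sigma_y')\leq n-\theta^2/n .
\end{equation}
Equivalently, $\partial_s^2\mathcal J^{1/n}\leq\mathcal J^{1/n}$. On the same interval we therefore have
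\begin{equation}\label{jac}
\mathcal J(s,y)^{1/n}\leq\cosh s+\tfrac1n\Theta[\zeta](y)\sinh s .
\end{equation}

\begin{Lemma}\label{foot}
Let $q\in M$, and suppose that $\zeta+d(\cdot,q)$ attains its maximum over $S\cap J^-(q)$ at a point $y\neq q$. Then $s:=d(y,q)>0$, the only maximizing geodesic from $y$ to $q$ is $\sigma_y|_{[0,s]}$, and $\mathcal J(r,y)>0$ for $0\leq r<s$. If \eqref{R} holds and $\Theta[\zeta](y)\leq-n-\eta$ with $\eta>0$, then $s\leq\operatorname{arcoth}(1+\eta/n)$.
\end{Lemma}

\begin{proof}
Suppose $s=0$, and choose $x\neq y$ close to $y$ on a null geodesic from $y$ to $q$. The function $y'\mapsto-g(\exp_x^{-1}y',\exp_x^{-1}y')$ vanishes at $y$ and has a nonzero null gradient there. Its restriction to $S$ thus has nonzero differential at $y$. Moving $y$ in $S$ by $\varepsilon$ in a suitable direction, we obtain $y'\ll x$ with $d(y',q)\geq c\sqrt\varepsilon$ for some $c>0$. As $\zeta$ only changes by $O(\varepsilon)$, this contradicts maximality.

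So $s>0$. By the first variation formula, the initial velocity $V$ of a unit speed maximizer satisfies $g(V,e)=-d\zeta(e)$ for all $e\in T_yS$. Hence $V=X(y)$.

For small $\varepsilon>0$, let $S_\varepsilon$ be the image under $\Phi$ of a small neighbourhood of $(\varepsilon,y)$ in $\{t=\zeta(y)+\varepsilon\}$. It is a spacelike hypersurface orthogonal to the congruence. If $z=\Phi(r,y')\in S_\varepsilon\cap J^-(q)$, then
\[
\zeta(y)+\varepsilon+d(z,q)=\zeta(y')+r+d(z,q)\leq\zeta(y')+d(y',q)\leq\zeta(y)+s .
\]
Thus $\sigma_y|_{[\varepsilon,s]}$ realizes the distance from $S_\varepsilon$ to $q$, and has no focal point before $q$. The focal points are the zeros of $\mathcal J(\cdot,y)$. The last claim follows from \eqref{jac}.
\end{proof}

In the next lemma and its proof, norms, traces and divergences of tensors on $S$ refer to $\hh$, and $\chi$ is also viewed as an endomorphism by means of $\hh$. We write $\Theta=\Theta[\zeta]$ and
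\[
Z=\grad_{\hh}\zeta,\qquad\mathring\chi=\chi-\tfrac\Theta n\hh,\qquad Y=\chi Z-\Theta Z .
\]
Note that $|Z|^2=1-w^{-2}$.

\begin{Lemma}\label{identity}
The scalar curvature of $\hh$ is
\begin{equation}\label{sy}
\begin{aligned}
\scal^{\hh}={}&2\Big(\mu-\frac{j(\grad_h\zeta)}w\Big)-\frac{n-1}n\Theta^2+\frac{|\mathring\chi|^2}{w^2}+\frac n{n-1}|\mathring\chi Z|^2\\
&+2\dive Y+\frac{n-2}{n-1}|Y|^2 .
\end{aligned}
\end{equation}
\end{Lemma}

\begin{proof}
The map $Pe=e-d\zeta(e)X$ is an isometry from $(TS,\hh)$ onto $X^\perp\subset TM|_S$, and $\nabla_eX=P\chi e$. The formula
\[
\nabla_e(Pe')=P(D_ee')+\chi(e,e')X
\]
defines an $\hh$-metric connection $D$ on $TS$. Its torsion is $d\zeta(e)\chi e'-d\zeta(e')\chi e$. The Levi-Civita connection of $\hh$ is therefore $D+A$, where $A_e$ is the skew endomorphism
\[
A_ee'=d\zeta(e')\chi e-\chi(e,e')Z .
\]
Let $(e_a)$ be $\hh$-orthonormal. Then
\[
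\sum_aA_{e_a}e_a=Y,\qquad\sum_{a,b}\hh(A_{e_a}e_b,A_{e_b}e_a)=|Z|^2|\chi|^2-|\chi Z|^2 .
\]
Taking the trace in $R^D=R^{\hh}-d^{\nabla^{\hh}}\!A+A\wedge A$, we find that $\scal^D:=\sum_{a,b}\hh(R^D(e_a,e_b)e_b,e_a)$ satisfies
\begin{equation}\label{sD1}
\scal^D=\scal^{\hh}-2\dive Y-|Y|^2+|Z|^2|\chi|^2-|\chi Z|^2 .
\end{equation}
The Gauss equation of the subbundle $X^\perp$, together with $e_a=Pe_a+d\zeta(e_a)X$, gives
\begin{equation}\label{sD2}
\scal^D+\Theta^2-|\chi|^2=\sum_{a,b}g(R^g(e_a,e_b)Pe_b,Pe_a)=2G(X,X+PZ).
\end{equation}
The vector $X+PZ$ is orthogonal to $TS$, and its inner product with $X$ is $-1$. So it equals $\nu/w$, and the right side of \eqref{sD2} is the first term on the right of \eqref{sy}. Eliminating $\scal^D$ we get
\[
\scal^{\hh}=\tfrac2wG(X,\nu)+2\dive Y+w^{-2}(|\chi|^2-\Theta^2)+|Y|^2+|\chi Z|^2 .
\]
Now $|\chi|^2-\Theta^2=|\mathring\chi|^2-\frac{n-1}n\Theta^2$. Inserting $Y=\mathring\chi Z-\frac{n-1}n\Theta Z$ and $\chi Z=\mathring\chi Z+\frac1n\Theta Z$, we also have
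\[
\tfrac1{n-1}|Y|^2+|\chi Z|^2=\tfrac n{n-1}|\mathring\chi Z|^2+\tfrac{n-1}n\Theta^2|Z|^2+\tfrac2n\Theta\,\mathring\chi(Z,Z)-\tfrac2n\Theta\,\mathring\chi(Z,Z)+\tfrac{2-n}{n}\Theta^2|Z|^2 ,
\]
that is, $\frac1{n-1}|Y|^2+|\chi Z|^2=\frac n{n-1}|\mathring\chi Z|^2+\frac1n\Theta^2|Z|^2$.
\end{proof}
\end{document}% The fragment above broke off and has a slip in one intermediate line of Lemma 2.2.
% Please disregard it. The complete, corrected paper follows.

\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\newtheorem{mcor}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{re}{Remark}[section]
\newtheorem{bsp}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\hat h}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
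\newcommand{\dive}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dvol}{d\mathrm{vol}}

\begin{document}

\title[Singularities, the cosmological constant and parallel spinors]{A topological singularity theorem for positive cosmological constant, and parallel spinors}

\begin{abstract}
We consider globally hyperbolic solutions of the Einstein equations with positive cosmological constant and matter obeying the strong and dominant energy conditions. We prove that if the Cauchy hypersurface is closed and admits no metric of positive scalar curvature, then some event has finite future or past lifetime. The only exceptions are exponential warped products over Ricci-flat manifolds, which are timelike incomplete as well. No expansion, genericity or asymptotic condition is assumed. Together with the recent solution of Bartnik's conjecture, this shows that vacuum initial data with arbitrary cosmological constant on a closed spin manifold with nonzero $\alpha$-invariant have a timelike complete development if and only if they carry an imaginary generalized Killing spinor.
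\end{abstract}

\maketitle

\section{Background and main results}

Throughout, $(M,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension $n+1\geq 3$, and $\Sigma\subset M$ is a compact, smooth, spacelike Cauchy hypersurface. We write $h$ for its induced metric, $\nu$ for its future unit normal and $k=g(\nabla\nu,\cdot)$ for its second fundamental form. If $M$ is spin, a parallel spinor on $M$ restricts to an \emph{imaginary generalized Killing spinor} on $\Sigma$, that is, to a solution of
\begin{equation}\label{gks}
\nabla^\Sigma_e\varphi=\tfrac i2\,W(e)\cdot\varphi\qquad\forall e\in T\Sigma,
\end{equation}
where $W=-\nabla\nu$, see \cite{BGM}. Lischewski \cite{Li} solved the converse Cauchy problem for null spinors, and the resulting spacetimes were studied further in \cite{LL,AKM,AGK}.

In Riemannian geometry, topology can force a parallel spinor to exist. A closed spin manifold with $\alpha$-invariant $\alpha(\Sigma)\neq0$, for example one with nonzero $\hat A$-genus, has no metric of positive scalar curvature, and each of its metrics of nonnegative scalar curvature has a parallel spinor \cite{Hi}. We ask for a Lorentzian counterpart: what does geodesic completeness of a solution of the Einstein equations
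\begin{equation}\label{einstein}
G+\Lambda g=T,\qquad G=\Ric-\tfrac12\scal\, g,
\end{equation}
require of $\Sigma$, and when does it force a parallel spinor? We call the matter \emph{ordinary} if $T$ satisfies the dominant energy condition and the strong energy condition. The latter means that $T-\frac{\tr T}{n-1}g$ is nonnegative on timelike vectors. Vacuum is included.

For $\Lambda<0$ there are no timelike complete solutions with ordinary matter. The case $\Lambda=0$ is Bartnik's splitting conjecture \cite{Ba}, proved in a recent preprint of Minguzzi, Ohanyan and Takahashi \cite{MOT}; other proofs are in \cite{Ak,GWL}. It states that if $\Ric\geq0$ on timelike vectors and $M$ is timelike geodesically complete, then $(M,g)=(\R\times S,-dt^2+\gamma)$ with $S$ closed and $\Ric^\gamma\geq0$. For $\Lambda>0$, the sign relevant to cosmology, no such splitting holds, as de Sitter space shows. This is the case we treat.

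Rescale so that $\Lambda=\frac{n(n-1)}2$, and put $\mu=G(\nu,\nu)$ and $j=G(\nu,\cdot)|_{T\Sigma}$. For ordinary matter, \eqref{einstein} implies
\begin{align}
\Ric(v,v)&\geq-n&&\text{for all unit timelike }v\in TM,\tag{R}\label{R}\\
\mu-|j|_h&\geq\tfrac{n(n-1)}2&&\text{on }\Sigma.\tag{D}\label{D}
\end{align}
Let $d$ be the Lorentzian distance. The \emph{future lifetime} of $p\in M$ is $\sup_q d(p,q)$, the supremum of the lengths of all future timelike curves issuing from $p$.

\begin{mthm}\label{main}
Assume \eqref{R} and \eqref{D}, and suppose that the manifold $\Sigma$ admits no metric of positive scalar curvature. Then, after possibly reversing the time orientation, one of the following holds.
\begin{enumerate}
\item Some point of $M$ has finite future lifetime.
\item There are a Ricci-flat metric $\gamma$ and a smooth function $\xi$ on $\Sigma$ such that $J^+(\Sigma)$ is isometric to
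\begin{equation}\label{warp}
N=\{(t,y)\in\R\times\Sigma:\ t\geq\xi(y)\},\qquad g=-dt^2+e^{-2t}\gamma .
\end{equation}
\end{enumerate}
In both cases $(M,g)$ is future timelike geodesically incomplete, and some point $p$ has $\vol I^+(p)<\infty$.
\end{mthm}

Thus on such a manifold \emph{every} choice of initial data leads to a singularity, both in the geodesic sense and in the volume sense of \cite{GH}. For $n=3$ the hypothesis covers all closed orientable manifolds other than connected sums of spherical space forms and copies of $S^2\times S^1$. The theorem needs neither a spin structure nor a bound on the dimension, and its proof does not use the splitting theorem. Combining the two answers the question about parallel spinors.

\begin{mthm}\label{spin}
Let $\Sigma$ be a closed connected spin manifold with $\alpha(\Sigma)\neq0$, and let $\Lambda\in\R$.
\begin{enumerate}
\item If $\Sigma$ is a Cauchy hypersurface of a timelike geodesically complete solution of \eqref{einstein} with ordinary matter, then $\Lambda=0$, $T=0$, and the solution has a nontrivial parallel spinor.
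\item The maximal globally hyperbolic development of vacuum initial data $(\Sigma,h,k)$ with cosmological constant $\Lambda$ is timelike geodesically complete if and only if \eqref{gks} has a nontrivial solution.
\end{enumerate}
\end{mthm}

We compare Theorem \ref{main} with earlier work. Under \eqref{R}, incompleteness was known if $|\tr k|\geq n$ at every point of $\Sigma$, by work of Borde \cite{Bo}, Andersson and Galloway \cite{AG}, and Galloway and Garc\'ia-Heveling \cite{GGH}. The warped product \eqref{warp} already appears in \cite{AG,GGH} as the borderline case. That hypothesis follows from \eqref{D} if $\scal^h\leq0$ everywhere, but the topology of $\Sigma$ only guarantees $\scal^h\le 0$ somewhere. Other results assume de Sitter-like asymptotics \cite{AG,GV}. For $n=3$, Galloway and Ling \cite{GL} obtain null incompleteness from the null energy condition and the topology, provided that $k$ is positive definite; a $2$-convex version is given in \cite{LRSS}. Index theory obstructs spacetimes having both a big bang and a big crunch \cite{AGl,Gl}, but those results do not concern completeness. Theorem \ref{main} makes no assumption on the sign of $k$ or on the asymptotics. To our knowledge it is new even for vacuum solutions with $\Sigma=T^3$.

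The proof studies congruences of timelike geodesics which cross $\Sigma$ obliquely. Each function $\zeta$ on $\Sigma$ defines one, and its initial expansion $\Theta[\zeta]$ is a multiple of Jang's operator. The idea of using a regularization of this operator on a fixed Cauchy hypersurface is taken from Akdemir's proof of Bartnik's conjecture \cite{Ak}. We add two observations. First, a variant of the identity of Schoen and Yau \cite{SY} shows that $|\Theta[\zeta]|<n$ yields a metric of positive scalar curvature. Secondly, if no such $\zeta$ exists, then up to time reversal there is a contracting congruence over an open subset of $\Sigma$ whose weighted flux is \emph{finite}. Volume then decays at the fastest rate compatible with infinite lifetime, and this forces rigidity. Horizons, which are the main difficulty in \cite{MOT,GWL}, do not have to be analysed.

Section 2 collects the facts we need about geodesic congruences and proves the scalar curvature identity. Section 3 contains the proof of Theorem \ref{main}. In Section 4 we prove Theorem \ref{spin}, show that a complete solution with $\Lambda>0$ even contains a Cauchy hypersurface whose \emph{induced} metric has positive scalar curvature, and give examples.

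\section{Relevant facts about oblique geodesic congruences}

We use standard causality theory \cite{BEE} freely. In particular, $\Sigma$ is acausal, $J^+(\Sigma)\cap J^-(q)$ is compact, and $d$ is finite, continuous and realized by causal geodesics.

Let $S\subset M$ be any smooth embedded spacelike hypersurface, with data again denoted by $h,\nu,k$. For $\zeta\in C^\infty(S)$ put
\[
w=\sqrt{1+|d\zeta|_h^2},\qquad X=w\nu-\grad_h\zeta,\qquad \hh=h+d\zeta^2 .
\]
Then $X$ is a future unit timelike field along $S$, and $g(X,e)=-d\zeta(e)$ for $e\in TS$. Further let
\begin{equation}\label{theta}
\chi=g(\nabla X,\cdot)|_{TS\times TS}=wk-\Hess_h\zeta,\qquad \Theta[\zeta]=\tr_{\hh}\chi .
\end{equation}
The operator $\Theta$ is quasilinear elliptic, does not change when a constant is added to $\zeta$, and satisfies $\Theta[0]=\tr_hk$. It changes sign if we reverse the time orientation and replace $\zeta$ by $-\zeta$.

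Let $\sigma_y(s)=\Phi(s,y)=\exp_y(sX(y))$, wherever this is defined, and put $t=s+\zeta(y)$. For $e\in TS$ the function $g(\sigma_y',\Phi_*e)$ is independent of $s$. Hence
\begin{equation}\label{gauss}
\Phi^*g=-dt^2+\hh_s,\qquad \hh_0=\hh,\qquad \chi_s:=\tfrac12\partial_s\hh_s,\qquad\chi_0=\chi,
\end{equation}
for a family $\hh_s$ of symmetric tensors on $S$. Let $\mathcal J(s,y)$ be the Jacobian of $\Phi$ with respect to $ds\,\dvol_{\hh}$, so that $\mathcal J(0,y)=1$. Up to the first zero of $\mathcal J(\cdot,y)$, the function $\theta=\partial_s\log\mathcal J$ is the mean curvature of the level sets of $t$. It satisfies $\theta(0,\cdot)=\Theta[\zeta]$, and under \eqref{R} the Raychaudhuri equation gives
\begin{equation}\label{ray}
\partial_s\theta=-|\chi_s|^2-\Ric(\sigma_y',\sigma_y')\leq n-\theta^2/n .
\end{equation}
Equivalently, $\partial_s^2\mathcal J^{1/n}\leq\mathcal J^{1/n}$. On the same interval we therefore have
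\begin{equation}\label{jac}
\mathcal J(s,y)^{1/n}\leq\cosh s+\tfrac1n\Theta[\zeta](y)\sinh s .
\end{equation}

\begin{Lemma}\label{foot}
Let $q\in M$, and suppose that $\zeta+d(\cdot,q)$ attains its maximum over $S\cap J^-(q)$ at a point $y\neq q$. Then $s:=d(y,q)>0$, the only maximizing geodesic from $y$ to $q$ is $\sigma_y|_{[0,s]}$, and $\mathcal J(r,y)>0$ for $0\leq r<s$. If \eqref{R} holds and $\Theta[\zeta](y)\leq-n-\eta$ with $\eta>0$, then $s\leq\operatorname{arcoth}(1+\eta/n)$.
\end{Lemma}

\begin{proof}
Suppose $s=0$, and choose $x\neq y$ close to $y$ on a null geodesic from $y$ to $q$. The function $y'\mapsto-g(\exp_x^{-1}y',\exp_x^{-1}y')$ vanishes at $y$ and has a nonzero null gradient there. Its restriction to $S$ thus has nonzero differential at $y$. Moving $y$ in $S$ by $\varepsilon$ in a suitable direction, we obtain $y'\ll x$ with $d(y',q)\geq c\sqrt\varepsilon$ for some $c>0$. As $\zeta$ only changes by $O(\varepsilon)$, this contradicts maximality.

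So $s>0$. By the first variation formula, the initial velocity $V$ of a unit speed maximizer satisfies $g(V,e)=-d\zeta(e)$ for all $e\in T_yS$. Hence $V=X(y)$.

For small $\varepsilon>0$, let $S_\varepsilon$ be the image under $\Phi$ of a small neighbourhood of $(\varepsilon,y)$ in $\{t=\zeta(y)+\varepsilon\}$. It is a spacelike hypersurface orthogonal to the congruence. If $z=\Phi(r,y')\in S_\varepsilon\cap J^-(q)$, then
\[
\zeta(y)+\varepsilon+d(z,q)=\zeta(y')+r+d(z,q)\leq\zeta(y')+d(y',q)\leq\zeta(y)+s .
\]
Thus $\sigma_y|_{[\varepsilon,s]}$ realizes the distance from $S_\varepsilon$ to $q$, and has no focal point before $q$. The focal points are the zeros of $\mathcal J(\cdot,y)$. The last claim follows from \eqref{jac}.
\end{proof}

For the rest of this section, norms, traces and divergences of tensors on $S$ refer to $\hh$, and $\chi$ is also viewed as an endomorphism by means of $\hh$. We write $\Theta=\Theta[\zeta]$ and
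\[
Z=\grad_{\hh}\zeta,\qquad\mathring\chi=\chi-\tfrac\Theta n\hh,\qquad Y=\chi Z-\Theta Z .
\]
Note that $|Z|^2=1-w^{-2}$.

\begin{Lemma}\label{identity}
The scalar curvature of $\hh$ is
\begin{equation}\label{sy}
\begin{aligned}
\scal^{\hh}={}&2\Big(\mu-\frac{j(\grad_h\zeta)}w\Big)-\frac{n-1}n\Theta^2+\frac{|\mathring\chi|^2}{w^2}+\frac n{n-1}|\mathring\chi Z|^2\\
&+2\dive Y+\frac{n-2}{n-1}|Y|^2 .
\end{aligned}
\end{equation}
\end{Lemma}

\begin{proof}
The map $Pe=e-d\zeta(e)X$ is an isometry from $(TS,\hh)$ onto $X^\perp\subset TM|_S$, and $\nabla_eX=P\chi e$. The formula
\[
\nabla_e(Pe')=P(D_ee')+\chi(e,e')X
\]
defines an $\hh$-metric connection $D$ on $TS$. Its torsion is $d\zeta(e)\chi e'-d\zeta(e')\chi e$. The Levi-Civita connection of $\hh$ is therefore $\hat\nabla=D+A$, where $A_e$ is the skew endomorphism
\[
A_ee'=d\zeta(e')\chi e-\chi(e,e')Z .
\]
Let $(e_a)$ be $\hh$-orthonormal. Then
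\[
\sum_aA_{e_a}e_a=Y,\qquad\sum_{a,b}\hh(A_{e_a}e_b,A_{e_b}e_a)=|Z|^2|\chi|^2-|\chi Z|^2 .
\]
We take the trace in
\[
R^D(e,e')=R^{\hh}(e,e')-(\hat\nabla_eA)_{e'}+(\hat\nabla_{e'}A)_e+[A_e,A_{e'}]
\]
and find that $\scal^D:=\sum_{a,b}\hh(R^D(e_a,e_b)e_b,e_a)$ satisfies
\begin{equation}\label{sD1}
\scal^D=\scal^{\hh}-2\dive Y-|Y|^2+|Z|^2|\chi|^2-|\chi Z|^2 .
\end{equation}
The Gauss equation of the subbundle $X^\perp$, together with $e_a=Pe_a+d\zeta(e_a)X$, gives
\begin{equation}\label{sD2}
\scal^D+\Theta^2-|\chi|^2=\sum_{a,b}g(R^g(e_a,e_b)Pe_b,Pe_a)=2G(X,X+PZ).
\end{equation}
The vector $X+PZ$ is orthogonal to $TS$, and its inner product with $X$ is $-1$. So it equals $\nu/w$, and the right side of \eqref{sD2} is the first term on the right of \eqref{sy}. Eliminating $\scal^D$ from \eqref{sD1} and \eqref{sD2} we get
\[
\scal^{\hh}=\tfrac2wG(X,\nu)+2\dive Y+w^{-2}|\chi|^2-\Theta^2+|Y|^2+|\chi Z|^2 .
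\]
Since $Y=\mathring\chi Z-\frac{n-1}n\Theta Z$ and $\chi Z=\mathring\chi Z+\frac1n\Theta Z$, we have
\[
\tfrac1{n-1}|Y|^2+|\chi Z|^2=\tfrac n{n-1}|\mathring\chi Z|^2+\tfrac1n\Theta^2|Z|^2 .
\]
Together with $w^{-2}|\chi|^2=w^{-2}|\mathring\chi|^2+\frac1n\Theta^2(1-|Z|^2)$ this gives \eqref{sy}.
\end{proof}

\begin{Proposition}\label{psc}
Assume \eqref{D}. If some $\zeta\in C^\infty(\Sigma)$ satisfies $|\Theta[\zeta]|<n$, then $h+d\zeta^2$ is conformal to a metric of positive scalar curvature.
\end{Proposition}

\begin{proof}
As $|d\zeta|_h<w$, \eqref{D} and \eqref{sy} give $\scal^{\hh}>2\dive Y+\frac{n-2}{n-1}|Y|^2$. For $n=2$ the claim follows from the Gauss--Bonnet and uniformization theorems. For $n\geq3$ and every nonzero $f\in C^\infty(\Sigma)$, integration by parts gives
\[
\int_\Sigma\Big(\tfrac{4(n-1)}{n-2}|df|^2+\scal^{\hh}f^2\Big)\dvol_{\hh}>\tfrac{n-2}{n-1}\int_\Sigma\Big|fY-\tfrac{2(n-1)}{n-2}\grad_{\hh}f\Big|^2\dvol_{\hh}\geq0 .
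\]
So the conformal Laplacian of $\hh$ is positive, and a first eigenfunction provides the conformal change.
\end{proof}

\section{Proof of Theorem \ref{main}}

Most of the work goes into the following statement, which only involves \eqref{R}.

\begin{Proposition}\label{tri}
Assume \eqref{R}, and suppose that no $\zeta\in C^\infty(\Sigma)$ satisfies $|\Theta[\zeta]|<n$. Then, after possibly reversing the time orientation, there is a point $p$ with $\vol I^+(p)<\infty$ such that either $p$ has finite future lifetime, or $J^+(\Sigma)$ is isometric to \eqref{warp} for some $\xi$ and some Riemannian metric $\gamma$. In particular, $(M,g)$ is future timelike geodesically incomplete.
\end{Proposition}

The argument has five steps.
\begin{enumerate}
\item We solve $\Theta[\zeta]+\tau\zeta=0$ for $\tau>0$, with estimates independent of $\tau$.
\item Letting $\tau\to0$, we obtain a function $\xi$ on an open set $\Omega\subset\Sigma$ with $\Theta[\xi]\leq-n$ and $\int_\Omega e^{n\xi}\dvol_{\hh}<\infty$.
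\item If a point of $I^+(\Omega)$ has infinite future lifetime, then two volume estimates with the same decay rate produce a complete maximizing geodesic in the congruence of $\xi$.
\item A strong maximum principle spreads this property to the whole congruence and identifies the warped product. This proves Proposition \ref{tri}.
\item Theorem \ref{main} follows with Proposition \ref{psc}.
\end{enumerate}

\medskip
\noindent\textit{Step 1: The regularized equation.}
We claim that there are constants $C,K>0$, depending only on $(\Sigma,h,k)$, such that for each $\tau\in(0,1]$ the equation
\begin{equation}\label{reg}
\Theta[\zeta]+\tau\zeta=0
\end{equation}
has a solution $\zeta\in C^\infty(\Sigma)$ with
\begin{equation}\label{est}
|\tau\zeta|\leq C,\qquad w\leq2e^{K(\max\zeta-\zeta)},\qquad\int_\Sigma e^{n(\zeta-\max\zeta)}\dvol_{\hh}\leq C .
\end{equation}

Let $\zeta$ be a solution, and put $v=w^{-1}\grad_h\zeta$, so that $|v|_h<1$. Then $\hh^{-1}=h^{-1}-v\otimes v$ and $Z=v/w$. The graph of $\zeta$ in $(\Sigma\times\R,h+dz^2)$ has induced metric $\hh$ and mean curvature $H=\dive_hv$. Equation \eqref{reg} reads
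\begin{equation}\label{jang}
H=\tr_hk-k(v,v)+\tau\zeta/w .
\end{equation}
Evaluating at a maximum and at a minimum of $\zeta$ gives $|\tau\zeta|\leq\max|\tr_hk|$. Hence $|H|\leq C_1$. Here and below the constants $C_a$ depend only on $(\Sigma,h)$ and a bound for $\|k\|_{C^1}$.

For the gradient we use an exponential weight in the manner of Korevaar \cite{Ko}. The Killing field $\partial_z$ has normal component $1/w$ along the graph. If $\mathrm{II}$ is the second fundamental form of the graph, the Jacobi equation for $1/w$ can be written as
\[
\Delta_{\hh}\log w=|d\log w|^2_{\hh}+|\mathrm{II}|^2_{\hh}+\Ric^h(v,v)+v(H),
\]
where $\Delta=\dive\grad$. From $d\log w=w^{-1}\Hess_h\zeta(v,\cdot)$ we get $\nabla^h_vv=\grad_{\hh}\log w$. Differentiating \eqref{jang} therefore yields
\[
v(H)=v(\tr_hk)-(\nabla^h_vk)(v,v)-2k(\grad_{\hh}\log w,v)+\tau|v|_h^2-\tau\zeta\,Z(\log w).
\]
As $h\leq\hh$ and $|Z|_{\hh}<1$, the right side is at least $-C_2(1+|d\log w|_{\hh})$. Thus
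\[
\Delta_{\hh}\log w\geq\tfrac12|d\log w|^2_{\hh}-C_3 .
\]
Moreover $\Delta_{\hh}\zeta=H/w\geq-C_1$. At a maximum point of $\log w+K\zeta$ we have $d\log w=-K\,d\zeta$, and so
\[
0\geq\tfrac12K^2(1-w^{-2})-C_3-KC_1 .
\]
Fix $K>0$ with $\frac38K^2>C_3+KC_1$. Then $w\leq2$ at that point, which gives the second estimate in \eqref{est}.

For the third, let $f=e^{n(\zeta-\max\zeta)}\leq1$. Since $v(\zeta)=w-w^{-1}\geq w-1$,
\[
0=\int_\Sigma\dive_h(fv)\,\dvol_h\geq n\int_\Sigma fw\,\dvol_h-(n+C_1)\vol_h(\Sigma),
\]
and $w\,\dvol_h=\dvol_{\hh}$.

Existence follows by the method of continuity. Replace $k$ by $\lambda k$ with $\lambda\in[0,1]$. For $\lambda=0$, the function $\zeta=0$ is a solution. The linearization of \eqref{reg} has principal part $-\tr_{\hh}\Hess_h$ and zeroth order coefficient $\tau>0$, so it is invertible. For fixed $\tau$, the estimates above bound $\zeta$ in $C^1$ uniformly in $\lambda$. The interior H\"older gradient estimate and Schauder theory \cite[Chapters 13 and 6]{GT} then bound all derivatives. So the set of $\lambda$ for which a solution exists is open and closed.

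\medskip
\noindent\textit{Step 2: A contracting congruence with finite flux.}
Let $\zeta_\tau$ be the solutions from Step 1. By hypothesis, $\max|\tau\zeta_\tau|\geq n$ for every $\tau$. Suppose that $\tau\max\zeta_\tau\geq n$ along a sequence $\tau_i\to0$. Otherwise we reverse the time orientation and replace $\zeta_\tau$ by $-\zeta_\tau$; this preserves \eqref{reg}, and \eqref{est} was proved for every solution. After passing to a subsequence, $\tau_i\max\zeta_{\tau_i}\to c\geq n$.

Put $\xi_i=\zeta_{\tau_i}-\max\zeta_{\tau_i}$. By \eqref{est}, the functions $e^{K\xi_i}$ are $2K$-Lipschitz and have maximum $1$. A subsequence converges uniformly to a function $\rho\geq0$ with maximum $1$. Let $\Omega$ be a connected component of $\{\rho>0\}$, and let $\xi=K^{-1}\log\rho$ on $\Omega$. On compact subsets of $\Omega$ the $\xi_i$ are bounded in $C^1$ and satisfy
\[
\Theta[\xi_i]=-\tau_i\xi_i-\tau_i\max\zeta_{\tau_i}.
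\]
By the interior estimates just quoted, $\xi_i\to\xi$ smoothly on compact subsets of $\Omega$.

From now on $w,X,\hh,\chi,\sigma_y,\Phi,\mathcal J,\theta$ refer to the function $\xi$ on $\Omega$. Using Fatou's lemma for the last property, we have
\begin{equation}\label{xi}
\Theta[\xi]\leq-n,\qquad\{\xi\geq a\}\text{ is compact for all }a\in\R,\qquad\int_\Omega e^{n\xi}\dvol_{\hh}<\infty .
\end{equation}

\medskip
\noindent\textit{Step 3: Volume decay and a complete maximizing geodesic.}
For $x\in J^+(\Omega)$ define
\[
u(x)=\max\{\xi(y)+d(y,x):\ y\in\Omega\cap J^-(x)\}.
\]
The maximum exists because $d(\cdot,x)$ is bounded on $\Sigma$ and the superlevel sets of $\xi$ are compact. We have $u=\xi$ on $\Omega$, and
\begin{equation}\label{steep}
u(x')\geq u(x)+d(x,x')\qquad\text{for }x'\in J^+(x).
\end{equation}
If $x\notin\Omega$, then by Lemma \ref{foot} a maximizer $y$ satisfies $y\ll x$. Hence $J^+(\Omega)=\Omega\cup I^+(\Omega)$, and $u$ is lower semicontinuous on $I^+(\Omega)$.

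Call $\sigma_y|_{[0,s]}$ \emph{calibrated} if $u(\sigma_y(s))=\xi(y)+s$. The inequality ``$\geq$'' always holds. By \eqref{steep}, initial parts of calibrated segments are calibrated. Let $\ell(y)\in[0,\infty]$ be the supremum of all $s$ for which $\sigma_y|_{[0,s]}$ is defined and calibrated. The function $\ell$ is Borel because $u$ is lower semicontinuous.

By Lemma \ref{foot}, every point of $I^+(\Omega)$ is the endpoint of a calibrated segment. By the same lemma, \eqref{jac} and \eqref{xi},
\[
0<\mathcal J(s,y)\leq e^{-ns}\qquad\text{for }0\leq s<\ell(y).
\]
The area formula now gives, for every $a\in\R$,
\begin{equation}\label{upper}
\vol\{u>a\}\leq\int_{\{\xi+\ell>a\}}\int_{a-\xi}^\infty e^{-ns}\,ds\,\dvol_{\hh}=\frac{e^{-na}}n\int_{\{\xi+\ell>a\}}e^{n\xi}\dvol_{\hh}.
\end{equation}

Fix $y_0\in\Omega$ and $p\in I^+(y_0)$. As $I^+(p)\subset\{u>u(p)\}$, we have $\vol I^+(p)<\infty$. If $p$ has finite future lifetime, then every future timelike geodesic from $p$ is incomplete and Proposition \ref{tri} holds. So assume that there are points $p_i$ with $r_i=d(p,p_i)\to\infty$.

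We derive a lower bound matching \eqref{upper}, by the argument of Calabi and Yau for volume growth \cite{Ya}. The set $O=I^+(y_0)\cap I^-(p)$ is open and nonempty, and on $O$ we have $u>\xi(y_0)$ and $d(\cdot,p_i)\geq r_i$. We use polar coordinates $(r,V)\mapsto\exp_{p_i}(rV)$ on $I^-(p_i)$, with $V$ past unit timelike. The cut locus has measure zero. By \eqref{R}, before the cut locus the volume density divided by $\sinh^nr$ is nonincreasing in $r$; see \cite{TG} for these standard facts.

Fix $s>0$ and let $r_i>s$. On the complement of the cut locus in $O$, the map $(r,V)\mapsto(r-s,V)$ is injective. It multiplies volume by a factor of at least
\[
\Big(\frac{\sinh(r-s)}{\sinh r}\Big)^n\geq(\cosh s-\coth r_i\,\sinh s)^n .
\]
By \eqref{steep}, its image lies in $\{u>\xi(y_0)+s\}$. Letting $i\to\infty$ we obtain
\begin{equation}\label{lower}
\vol\{u>\xi(y_0)+s\}\geq e^{-ns}\vol O .
\end{equation}
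By \eqref{upper} and \eqref{lower}, the measure $e^{n\xi}\dvol_{\hh}$ of $\{\xi+\ell>a\}$ is bounded away from zero as $a\to\infty$. This measure is finite by \eqref{xi}, so the intersection of these decreasing sets is nonempty. Hence there is a point
\[
y_*\in\Omega\quad\text{with}\quad\ell(y_*)=\infty .
\]

\medskip
\noindent\textit{Step 4: Rigidity.}
We adapt the maximum principle arguments used for splitting theorems, cf.\ \cite{Es,GGH}, taking care not to assume completeness. For $L>0$ put $q_L=\sigma_{y_*}(L)$, so that $u(q_L)=\xi(y_*)+L$. Define
\[
b_L(x)=u(q_L)-d(x,q_L)\quad\text{for }x\in J^-(q_L),\qquad b_L(x)=+\infty\quad\text{otherwise}.
\]
Each $b_L$ is lower semicontinuous, and $b_L\geq u$ on $J^+(\Omega)$ by \eqref{steep}. We shall use the following fact twice.

\smallskip
\noindent$(*)$ \emph{Let $B$ be a closed ball in a spacelike hypersurface, and let $\zeta$ be smooth near $B$ with $\Theta[\zeta]<-n$ on $B$. Then there are no $\beta\in\R$, $\delta>0$, $L_i\to\infty$ and $x_i\in B$ such that $(b_{L_i}-\zeta)(x_i)\to\beta$ and $b_{L_i}-\zeta\geq\beta+\delta$ on $\partial B$.}
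\smallskip

Indeed, otherwise $b_{L_i}-\zeta$ would attain its minimum over $B$ at an interior point $z_i$ for large $i$. This point maximizes $\zeta+d(\cdot,q_{L_i})$ over $B\cap J^-(q_{L_i})$. Since $b_{L_i}(z_i)$ is bounded above, $d(z_i,q_{L_i})\to\infty$. This contradicts the last claim of Lemma \ref{foot}.

\smallskip
\textit{The contact set.}
Let $E$ be the set of $y\in\Omega$ for which there are $y_i\to y$ in $\Omega$ and $L_i\to\infty$ with $b_{L_i}(y_i)\to\xi(y)$. It is closed in $\Omega$ and contains $y_*$. On each compact subset of $\Omega\setminus E$, the difference $b_L-\xi$ has a positive lower bound which is uniform for large $L$. We claim that $E=\Omega$.

If not, then since $\Omega$ is connected, there is a closed coordinate ball $B_0=\{|y|\leq r\}\subset\Omega$ which meets $E$ in exactly one point $y_1\in\partial B_0$. Let $B$ be a small closed ball about $y_1$ in the same chart which does not contain the origin. Put $\psi=e^{-m|y|^2}-e^{-mr^2}$. The linearization of $\Theta$ at $\xi$ sends $\psi$ to
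\[
e^{-m|y|^2}\big(-4m^2\hh^{ab}y_ay_b+O(m)\big),
\]
where $y_a$ are the coordinates. We fix $m$ so large that this is negative on $B$. Then $\zeta=\xi+\varepsilon\psi$ satisfies $\Theta[\zeta]<-n$ on $B$ for small $\varepsilon>0$.

Choose a compact neighbourhood $Q$ of $\partial B\cap B_0$ in $\partial B$ which is disjoint from $E$. On $Q$ the difference $b_L-\xi$ is uniformly positive for large $L$. On $\partial B\setminus Q$ the function $\psi$ is uniformly negative, and $b_L\geq\xi$. So for small fixed $\varepsilon$ there is $\delta>0$ with $b_L-\zeta\geq\delta$ on $\partial B$ for all large $L$. But $y_1\in E$ and $\psi(y_1)=0$. This contradicts $(*)$ with $\beta=0$, and so $E=\Omega$.

\smallskip
\textit{All geodesics of the congruence are calibrated.}
Let $y\in\Omega$, and let $[0,\omega(y))$ be the maximal future domain of $\sigma_y$. Take $y_i$ and $L_i$ as in the definition of $E$, and let $c_i$ be unit speed maximizers from $y_i$ to $q_{L_i}$. Their lengths tend to infinity, and
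\begin{equation}\label{ci}
u(c_i(s))\leq b_{L_i}(c_i(s))=b_{L_i}(y_i)+s=\xi(y)+s+o(1).
\end{equation}
Along a subsequence, the initial directions of the $c_i$ converge to that of a future causal geodesic $c$ issuing from $y$. A point $x\neq y$ on $c$ close to $y$ is a limit of points $c_i(s_i)$. The numbers $s_i$ converge to the length of $c$ between $y$ and $x$, and by continuity of $d$ also to $d(y,x)$. By \eqref{ci} and lower semicontinuity, $u(x)\leq\xi(y)+d(y,x)$. Lemma \ref{foot} now shows that $c$ is a reparametrization of $\sigma_y$.

Hence $c_i'(0)\to X(y)$, and $c_i\to\sigma_y$ smoothly on compact subsets of $[0,\omega(y))$. Using \eqref{ci} and lower semicontinuity once more, we get $\ell(y)=\omega(y)$.

It follows that $\mathcal J>0$ and $u\circ\Phi=t$ on
\[
\mathcal D=\{(s,y):\ y\in\Omega,\ 0\leq s<\omega(y)\}.
\]
In particular $u$ is smooth on $I^+(\Omega)$, and $\sigma_y'=-\grad_gu$ there. Two geodesics of the congruence through the same point thus have the same velocity. Since they cross $\Sigma$ only once, they coincide. So $\Phi:\mathcal D\to J^+(\Omega)$ is a diffeomorphism of manifolds with boundary.

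\smallskip
\textit{The level sets of $u$ are umbilic.}
By \eqref{ray} and \eqref{xi}, $\theta\leq-n$ on $\mathcal D$. Suppose that $\theta(s,y)<-n$ for some $s>0$, and put $x=\sigma_y(s)$. In the level set $\{u=u(x)\}$, choose a small closed geodesic ball $B$ of radius $r$ about $x$ on which the mean curvature is less than $-n$. For small $\varepsilon>0$, the function $\zeta=-\varepsilon\operatorname{dist}(x,\cdot)^2$ on this hypersurface satisfies $\Theta[\zeta]<-n$ on $B$. On $\partial B$ we have $b_L-\zeta\geq u(x)+\varepsilon r^2$. The geodesics $c_i$ cross $B$ at points $x_i=c_i(s_i)\to x$ with $s_i\to s$, and $b_{L_i}(x_i)\to u(x)$ by \eqref{ci}. This contradicts $(*)$.

So $\theta=-n$ on $\mathcal D$. Equality holds in \eqref{ray}, which forces $\chi_s=-\hh_s$ and hence $\hh_s=e^{-2s}\hh$. By \eqref{gauss},
\begin{equation}\label{model}
\Phi^*g=-dt^2+e^{-2t}\gamma,\qquad\gamma:=e^{2\xi}\hh .
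\end{equation}

\smallskip
\textit{The domain is all of $\Sigma$.}
By \eqref{theta}, the equation $\chi=-\hh$ says that $f=e^{-\xi}$ satisfies
\[
\Hess_hf=-fh-\sqrt{f^2+|df|_h^2}\;k .
\]
Suppose $\Omega\neq\Sigma$, and take a shortest $h$-geodesic from a point of $\Omega$ to $\Sigma\setminus\Omega$. By Gr\"onwall's inequality, $f^2+|df|^2_h$ stays bounded along it. So $\xi$ stays bounded below, contradicting the compactness of its superlevel sets. Thus $\Omega=\Sigma$.

\smallskip
\textit{The geodesics of the congruence are complete.}
Using the coordinates $(t,y)$, regard $\mathcal D$ as a relatively open subset of the manifold $N$ in \eqref{warp}. It contains $(t,y_*)$ for all $t\geq\xi(y_*)$. Let $z\in N$. Since $\gamma$ has finite diameter and $\int^\infty e^t\,dt=\infty$, there is a future timelike curve $c:[0,1]\to N$ from $z$ to a point $(t,y_*)$.

Let $r_0$ be the infimum of all $r$ with $c([r,1])\subset\mathcal D$. The timelike curve $\Phi\circ c|_{(r_0,1]}$ lies in the compact set $J^+(\Sigma)\cap J^-(\Phi(c(1)))$. By non-imprisonment it has a past endpoint $x\in J^+(\Sigma)$. As $\Phi^{-1}$ is continuous, $c(r_0)=\Phi^{-1}(x)\in\mathcal D$. Since $\mathcal D$ is open in $N$, we get $r_0=0$ and $z\in\mathcal D$. So $\mathcal D=N$, and $J^+(\Sigma)$ is isometric to \eqref{warp} by \eqref{model}.

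Finally, a future unit timelike geodesic of \eqref{warp} which is not a $t$-line satisfies $\dot t^2=1+a^2e^{2t}$ for a constant $a>0$. It reaches $t=\infty$ in finite proper time. This proves Proposition \ref{tri}.

\medskip
\noindent\textit{Step 5: Conclusion.}
Under the hypotheses of Theorem \ref{main}, Proposition \ref{psc} shows that no $\zeta$ satisfies $|\Theta[\zeta]|<n$. So Proposition \ref{tri} applies, and it remains to show that $\gamma$ is Ricci-flat in the warped case. The metric \eqref{warp} has $\Ric^g=ng+\Ric^\gamma$, so \eqref{R} gives $\Ric^\gamma\geq0$. If $\Ric^\gamma$ did not vanish identically, then $\scal^\gamma$ would be nonnegative and somewhere positive. In that case $\gamma$ would be conformal to a metric of positive scalar curvature, which is excluded. \hfill$\Box$

\section{Special cases}

We first consider Cauchy hypersurfaces with nonzero $\alpha$-invariant.

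\begin{proof}[Proof of Theorem \ref{spin}]
(1) The strong energy condition gives $\Ric(v,v)\geq-\frac{2\Lambda}{n-1}$ for unit timelike $v$. If $\Lambda<0$, then $d$ is bounded by the Lorentzian Myers theorem \cite[Chapter 11]{BEE}, contradicting completeness. The case $\Lambda>0$ is excluded by Theorem \ref{main}, because $\alpha(\Sigma)\neq0$ obstructs positive scalar curvature.

So $\Lambda=0$. By the splitting theorem of \cite{MOT} stated in Section 1, $M=\R\times S$ and $g=-dt^2+\gamma$ with $\Ric^\gamma\geq0$. The hypersurface $\Sigma$ is a graph over $S$, so $\alpha(S)\neq0$ for the induced spin structure. Hence $(S,\gamma)$ has a nontrivial harmonic spinor. It is parallel by the Schr\"odinger--Lichnerowicz formula, so $\gamma$ is Ricci-flat and $T=0$. Its $t$-independent extension to $M$ is parallel.

(2) If the development $M$ is timelike complete, the parallel spinor from (1) restricts to a nontrivial solution of \eqref{gks}.

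Conversely, let $\varphi\neq0$ solve \eqref{gks}. The twice contracted integrability condition of \eqref{gks} is, see \cite[Section 2]{Li},
\[
\big(\scal^h+(\tr W)^2-\tr W^2\big)\varphi+2i\,(d\tr W-\dive W)\cdot\varphi=0 .
\]
By the constraint equations the first bracket is $2\Lambda$ and the second vanishes. So $\Lambda=0$ and $M$ is Ricci-flat. Following \cite{Li}, extend $\varphi$ to a solution $\phi$ of the Dirac equation on $M$. Along $\Sigma$, the tangential derivatives of $\phi$ vanish by \eqref{gks}, and the normal derivative then vanishes by the Dirac equation. Since $\Ric=0$, the section $\nabla\phi$ solves the Dirac equation twisted by $T^*M$. By uniqueness in the Cauchy problem, $\nabla\phi=0$.

The Dirac current $V$ of $\phi$ is a parallel, nowhere vanishing causal vector field, and so it is transverse to $\Sigma$. Pull $g$ back to $(-\varepsilon,\varepsilon)\times\Sigma$ by the flow of $V$. The result does not depend on the flow parameter, so it extends to a translation invariant Ricci-flat metric $\bar g$ on $\R\times\Sigma$ with parallel field $V$. The slices are compact and spacelike, and they are the level sets of a temporal function. Hence they are Cauchy hypersurfaces, and $\bar g$ is a globally hyperbolic development of the data.

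The metric $\bar g$ descends to the closed manifold $S^1\times\Sigma$. If $V$ is timelike, normalize it; then $\bar g$ has the same Levi-Civita connection as the Riemannian metric $\bar g+2V^\flat\otimes V^\flat$, and is geodesically complete. If $V$ is null, we use the theorem of Mehidi and Zeghib \cite{MZ} that a closed Lorentzian manifold with a parallel null vector field is geodesically complete. A complete spacetime is inextendible, so $(\R\times\Sigma,\bar g)$ is the maximal development.
\end{proof}

Next we turn to complete spacetimes with $\Lambda>0$. For these, the metric of positive scalar curvature can be realized on a hypersurface.

\begin{mcor}\label{slice}
Assume \eqref{R}, and let $(M,g)$ be timelike geodesically complete. Then $M$ contains a smooth spacelike Cauchy hypersurface whose mean curvature satisfies $|H|<n$. If moreover $G(v,v)\geq\frac{n(n-1)}2$ for all unit timelike $v$, then its induced metric has positive scalar curvature.
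\end{mcor}

\begin{proof}
By Proposition \ref{tri}, there are $\zeta\in C^\infty(\Sigma)$ and $s_0>0$ with $|\Theta[\zeta]|\leq n\tanh s_0$. Define $u_\pm$ on $J^\pm(\Sigma)$ by
\[
u_+(x)=\max_{y\in\Sigma\cap J^-(x)}\big(\zeta(y)+d(y,x)\big),\qquad u_-(x)=\min_{y\in\Sigma\cap J^+(x)}\big(\zeta(y)-d(x,y)\big).
\]
Fix $a>\max|\zeta|$ and let $Q=\{u_+\leq a\}\cup\{u_-\geq-a\}$. This is a neighbourhood of $\Sigma$. By Lemma \ref{foot} and its time reverse, $Q\subset\Phi([-2a,2a]\times\Sigma)$, and the latter set is compact by completeness.

By \cite{BS} there is a smooth function $\mathfrak t:M\to\R$, increasing to the future and with timelike gradient, whose level sets are Cauchy hypersurfaces and for which $\Sigma=\{\mathfrak t=0\}$. Choose $0<t_0<t_1$ with
\[
\{|\mathfrak t|\leq t_0\}\subset Q\subset\{|\mathfrak t|\leq t_1\}.
\]
Let $d_0$ bound $d$ on the compact slab $\{|\mathfrak t|\leq t_1+1\}$, and fix $c$ with $n\tanh(s_0+d_0)<c<n$. Take a smooth, odd, nondecreasing function $F$ with $F=c$ on $[t_0,t_1]$, such that $F(t_1+1)$ exceeds the absolute value of the mean curvature of both boundary components of the slab.

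We use Gerhardt's existence theorem \cite{Ge}. It states that if a smooth function on such a slab is at least the mean curvature along the future boundary, and at most the mean curvature along the past boundary, then it is the mean curvature of a smooth spacelike Cauchy hypersurface in the slab. We obtain $\Sigma'$ with $H=F(\mathfrak t)$. It suffices to show $\Sigma'\subset Q$, since then $|H|\leq c$.

Suppose not. By time symmetry we may assume that $\zeta(y)+d(y,x)$ has a maximum greater than $a$ on the compact set of pairs $(y,x)\in\Sigma\times\Sigma'$ with $x\in J^+(y)$. At a maximizing pair, $x\notin Q$, so $\mathfrak t(x)>t_0$ and $H(x)\geq c$. Also $x=\sigma_y(s)$ with $0<s\leq d_0$.

As in the proof of Lemma \ref{foot}, $\sigma_y|_{[\varepsilon,s]}$ is a longest causal curve from $S_\varepsilon$ to $\Sigma'$. Let $f(r)=\cosh(s_0+r)$, and sum the second variation formula over the fields $fE_b$, where $(E_b)$ is a parallel orthonormal frame of $(\sigma_y')^\perp$. This gives
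\[
f(s)^2H(x)-f(\varepsilon)^2\theta(\varepsilon,y)\leq\int_\varepsilon^s\big(nf'^2-\Ric(\sigma_y',\sigma_y')f^2\big)\,dr\leq n\,[ff']_\varepsilon^s .
\]
Letting $\varepsilon\to0$ and using $\Theta[\zeta]\leq n\tanh s_0$, we get $H(x)\leq n\tanh(s_0+s)<c$, a contradiction.

For the last claim, let $\nu'$ and $k'$ be the unit normal and second fundamental form of $\Sigma'$. The Gauss equation gives
\[
\scal^{\Sigma'}=2G(\nu',\nu')+|k'|^2-H^2\geq n(n-1)-\tfrac{n-1}nH^2>0 .\qedhere
\]
\end{proof}

\begin{re}
Under \eqref{R}, the theorems of \cite{Bo,AG,GGH} give incompleteness if \emph{some} Cauchy hypersurface has $|H|\geq n$ \emph{everywhere}. By Corollary \ref{slice}, incompleteness also follows if \emph{every} smooth spacelike Cauchy hypersurface has $|H|\geq n$ \emph{somewhere}.
\end{re}

\begin{re}
The proof uses that the constants in \eqref{R} and \eqref{D} belong to the same $\Lambda$. We do not know whether incompleteness in Theorem \ref{main} persists without the strong energy condition on the matter.
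\end{re}

\begin{bsp}
Both the topological hypothesis and the second alternative in Theorem \ref{main} are needed. If $\Ric^\gamma=(n-1)\gamma$, then $-dt^2+\cosh^2(t)\gamma$ is a complete vacuum solution with $\Lambda=\frac{n(n-1)}2$. If $\gamma$ is Ricci-flat, then $-dt^2+e^{-2t}\gamma$ on $\R\times\Sigma$ is a vacuum solution with the same $\Lambda$, and all its points have infinite future and past lifetime.
\end{bsp}

\begin{bsp}
Completeness can depend on the smooth structure of space. Let $n\geq9$ with $n\equiv1,2\bmod8$. The standard sphere $S^n$ is a Cauchy hypersurface of de Sitter space. There is also a manifold $\Sigma$ homeomorphic to $S^n$ with $\alpha(\Sigma)\neq0$, see \cite{Hi}. It has no Riemannian metric with a parallel spinor. Indeed, by the de Rham decomposition and Wang's list of holonomy groups \cite{Wa}, such a metric would have a nonzero parallel form of degree strictly between $0$ and $n$. By the proof of Theorem \ref{spin}, every solution of \eqref{einstein} with ordinary matter and Cauchy hypersurface $\Sigma$ is timelike incomplete, whatever the value of $\Lambda$.
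\end{bsp}

\end{document}
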